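\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{Extension of finitely smooth CR maps of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H40, 32V25}

\begin{abstract}
We show that a CR map between real analytic strictly pseudoconvex hypersurfaces in $\C^n$ and $\C^N$, $n\ge3$, is real analytic at every point once it has a finite number of derivatives depending only on $n$ and $N$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\C^n$ and $M'\subset\C^N$, $1<n\le N$, be real analytic strictly pseudoconvex hypersurfaces. An old problem asks whether a sufficiently regular CR map $f:M\to M'$ extends holomorphically across every point of $M$. Extension across a dense open subset was proved by Forstneri\v c \cite{Fo} for $f\in C^\infty$ and by Huang \cite{Hu} for $f\in C^{N-n+1}$. Pinchuk and Sukhov \cite{PS} obtained extension everywhere for $f\in C^\infty$ and $N<2n$. In arbitrary codimension, extension everywhere is known for $C^\infty$ maps into algebraic targets \cite{MMZ}, and for $C^{N-n+1}$ maps into spheres \cite{Mi} or compact algebraic targets \cite{SV}. Lamel and Mir \cite{LM} proved the convergence of formal maps for all $M$ and $M'$.

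Our main result is the following.

\begin{theorem}\label{main}
For $3\le n\le N$ there is an integer $k=k(n,N)$ with the following property. If $M\subset\C^n$ and $M'\subset\C^N$ are $C^\omega$ strictly pseudoconvex hypersurfaces, then every CR map $f:M\to M'$ of class $C^k$ extends holomorphically to a neighborhood of $M$.
\end{theorem}

Thus for $n\ge3$ the restriction $N<2n$ of \cite{PS} disappears, and $C^\infty$ is replaced by a finite smoothness which does not depend on the hypersurfaces. The Taylor polynomial of a CR function is the restriction of a holomorphic polynomial, so Theorem \ref{main} follows from a pointwise statement.

\begin{theorem}\label{point}
Let $n,N,M,M'$ be as above and let $f:M\to M'$ be a CR map of class $C^{N-n+1}$. Suppose that $f(z)=P(z)+O(|z-p|^k)$ on $M$ for a point $p\in M$ and a holomorphic polynomial map $P$, where $k=k(n,N)$. Then $f$ extends holomorphically to a neighborhood of $p$.
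\end{theorem}

The number $k$ given by the proof is large, and we do not know whether $N-n+1$ suffices. We also leave open the case $n=2$; the hypothesis $n\ge3$ enters only through Lemma \ref{degree}.

We use Pinchuk's scaling method. At every small scale the singularities of $f$ near $p$ behave like poles along a hypersurface of degree at most $2N^2$. If they obstructed the Taylor expansion of $f$, many widely separated scales could be recovered from one jet of $f$. This jet depends on too few parameters for that.

\section{Notations and preliminaries}

We write $z=(u,w)\in\C^{n-1}\times\C$ and $y\in\C^N$, and denote the conjugate variables by $\zeta=(\chi,\tau)$ and $\eta$. The dot product is bilinear, and $\bar g(\zeta)=\overline{g(\bar\zeta)}$. The variables $u,\chi$ have weight $1$ and $w,\tau$ have weight $2$. Put $\delta_r(u,w)=(ru,r^2w)$. A constant is \emph{dimensional} if it depends only on $n$ and $N$.

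Assume $p=0$ and $f(0)=0$. The map $f$ extends continuously and holomorphically to the pseudoconvex side of $M$. Let $\rho'(y,\bar y)$ be a strictly plurisubharmonic defining function of $M'$ whose complex Hessian at $0$ is the identity. Then
\begin{equation}\label{taylor}
\rho'(y,\eta)=\rho'(y,\eta_0)+\rho'(y_0,\eta)-\rho'(y_0,\eta_0)+(y-y_0)\cdot T(\eta-\eta_0),
\end{equation}
where the matrix $T$ is holomorphic in $(y,y_0,\eta,\eta_0)$ and $T(0)=I$.

For $a\in M$ near $0$ choose biholomorphic germs $\Lambda_a:(\C^n,0)\to(\C^n,a)$, real analytic in $a$, such that $\Lambda_a^{-1}(M)$ is given by $\operatorname{Im}w=|u|^2$ up to terms of weight $\ge3$. We take $\Lambda_0=\mathrm{id}$ and put
$$M_{a,r}=(\Lambda_a\circ\delta_r)^{-1}(M),\qquad g_{a,r}=g\circ\Lambda_a\circ\delta_r,\qquad g_r=g_{0,r}.$$
The complexification $\cM_{a,r}$ of $M_{a,r}$ has an equation $w=\tau+2iu\cdot\chi+O(r)$. Its right side is analytic in $(a,r)$, with polynomial Taylor coefficients. At $r=0$ we obtain
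$$\Omega=\{\operatorname{Im}w>|u|^2\},\qquad H=\partial\Omega,\qquad \cH=\{w-\tau=2iu\cdot\chi\}.$$
Both $(z,\chi)$ and $(u,\zeta)$ are coordinates on $\cM_{a,r}$. Let $X_j=\partial/\partial\chi_j$ in the first system and $Y_j=\partial/\partial u_j$ in the second.

The \emph{Hankel matrix} of a function $h$ on the circle $|w|=R$ has the entries $\int_{|w|=1}h(Rw)w^{i+j}\,dw$, $i,j\ge0$.

We call globally subanalytic sets \emph{definable}; see \cite{DM}. Three known results will be used.

\begin{itemize}
\item[(A)] A $C^{N-n+1}$ CR map $M\to M'$ extends holomorphically across a dense open set $\Sigma\subset M$ (\cite{Hu}; see also \cite[Corollary 2.11]{BX}).
\item[(B)] A formal holomorphic map sending $(M,0)$ into $M'$ converges \cite{LM}.
\item[(C)] Let $(\pi_\nu)$ be a sequence in a definable set $\Pi$. After passing to a subsequence, $\pi_\nu=\pi(x_\nu)$ with $x_\nu\to0$, for a map $\pi:(0,\varepsilon)^l\to\Pi$ each real coordinate of which is either zero or a Laurent monomial times an analytic unit at $0$. This is a form of Hironaka's rectilinearization theorem \cite{BM}.
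\end{itemize}

\section{Poles of formal families}

In this section homogeneity and degrees of polynomials in $z$ refer to the weights. A nonzero polynomial in $z$ and a nonzero polynomial in $\zeta$ are coprime in $\C[\cH]=\C[z,\chi]=\C[u,\zeta]$.

\begin{lemma}\label{cone}
Let $e(z)$ be an irreducible homogeneous polynomial not proportional to $w$, and let $g(z)$ be a homogeneous polynomial map not divisible by $e$. For a generic zero $\zeta$ of $\bar e$ there is a zero $z$ of $e$ with $(z,\zeta)\in\cH$ and $g(z)\cdot\bar g(\zeta)\ne0$.
\end{lemma}

\begin{proof}
Write $\bar\zeta=(u_0,w_0)$. Generically $w_0\ne0$ and $g(\bar\zeta)\ne0$. Take $z=\delta_\lambda\bar\zeta$, where $\lambda\in\C\setminus\{0\}$ solves $\lambda^2w_0-\bar w_0=2i\lambda|u_0|^2$.
\end{proof}

Call a rational map $\psi$ from $\C^n$ to $\C^N$ \emph{split} if
$$\psi(z)\cdot\bar\psi(\zeta)=A/D_1(z)+B/\bar D_1(\zeta)\quad\text{on }\cH$$
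for some $A,B\in\C[\cH]$ and $D_1\in\C[z]$. Put $d=2N^2$.

\begin{lemma}\label{degree}
Let $n\ge3$. The least common denominator $D$ of a split map $\psi$ has degree at most $d$ and has no zeros in $\Omega$.
\end{lemma}

\begin{proof}
Put $g=D\psi$. We may assume that $D$ divides $D_1$. By coprimality,
\begin{equation}\label{ideal}
g\cdot\bar g\in(D,\bar D)\subset\C[\cH].
\end{equation}
Suppose that a component $E$ of $\{D=0\}$ meets $\Omega$. By Liouville's theorem $E\not\subset\overline\Omega$. So $H$ separates the regular part of $E$, and $E\cap H$ is Zariski dense in $E$. By \eqref{ideal}, $g=0$ on $E\cap H$, hence on $E$. This contradicts the minimality of $D$.

Suppose next that $\psi$ is homogeneous. Then $D=w^\mu$ by Lemma \ref{cone}. We claim that $\mu<N$. Let $\mu>0$ and write $g=\sum g_j(u)w^j$, with $g_0\ne0$. Setting $\tau=0$ in \eqref{ideal} shows that $(u\cdot\chi)^\mu$ divides $\sum_j g_j(u)\cdot\bar g_0(\chi)(2iu\cdot\chi)^j$. These terms have different degrees in $\chi$. Hence the nonzero polynomial $K=g_0(u)\cdot\bar g_0(\chi)$ vanishes to some exact order $\mu'\ge\mu$ along $\{u\cdot\chi=0\}$.

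Since $n\ge3$, we have $u_1\chi_1\ne0$ at a generic point of this quadric. There the matrix $(\partial_{u_1}^i\partial_{\chi_1}^jK)_{0\le i,j\le\mu'}$ has zero entries for $i+j<\mu'$ and nonzero entries for $i+j=\mu'$. It is therefore invertible. Its rank is at most $N$, so $\mu'<N$. (Sharper rank bounds of this kind are in \cite{DL}.)

In general, consider the module $\mathcal L=\C[z]g+D\,\C[z]^N$, and mark top homogeneous parts by a star. For $h\in\mathcal L$ we have $h\cdot\bar h\in(D,\bar D)$. Since $D^*$ and $\bar D^*$ are coprime, $h^*\cdot\bar h^*\in(D^*,\bar D^*)$. Thus $h^*/D^*$ is split, and $w^Nh^*/D^*$ is a polynomial map.

Let $p(t)$ be the dimension of the space of polynomials of degree $\le t$, and let $\delta=\deg D$. Counting the elements of $\mathcal L$ of degree $\le t$ gives
$$Np(t-\delta)+p(t-\deg g)-p(t-\deg g-\delta)\le Np(t-\delta+2N).$$
As $p(t+1)-p(t)\sim c_nt^{n-1}$, we get $\delta\le2N^2$.
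\end{proof}

{\bf Remark.} For $n=2$ the function $u^{2\mu}/w^\mu$ is split for every $\mu$.

\begin{proposition}\label{formal}
Let $a(t),r(t)$ be real analytic germs vanishing at $0$. Let $F=\sum_{j\ge1}t^jF_j(z)$ be a formal series of maps holomorphic near a point of $H$, with $\rho'(F,\bar F)=0$ on $\cM_{a(t),r(t)}$.
\begin{itemize}
\item[(i)] The $F_j$ are rational.
\item[(ii)] Their poles lie in $\{D=0\}$, where $D$ has degree $\le d$ and no zeros in $\Omega$.
\item[(iii)] Suppose that $F_j$ is polynomial for $j<\kappa$, and that no $F_j$ has a pole on the circle $u=0$, $|w|=R$. Then every $m\times m$ minor of the Hankel matrix of a component of $F(t,0,w)$ has order at least $\kappa m^2/(4Nd)$ in $t$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We use a linear dependence argument of the type found in \cite{Fo,MMZ,Mi}. Let $\mathcal F$ be the field of meromorphic germs in $z$. Consider the fields $\cK=\C(\cH)$, $\cK_1=\mathcal F(\chi)$ and $\cK_2=\bar{\mathcal F}(u)$ of germs on $\cH$.

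Take a minimal relation $\sum e_ib_i=0$ with $e_i\in\mathcal F$, $b_i\in\cK_2$ and $b_1=1$. The $X_j$ kill $\mathcal F$ and preserve $\cK_2$, so the $b_i$ depend only on $z$. They are rational on an open family of hyperplanes, hence rational by Hurwitz's theorem on separate rationality. Thus $\mathcal F$ and $\cK_2$ are linearly disjoint over $\C(z)$. Consequently $\cK_1$ and $\cK_2$ are linearly disjoint over $\cK$.

Suppose that $\psi=F_j$ is the first coefficient which is not rational. Apply \eqref{taylor} with $y_0=\sum_{i<j}t^iF_i$ and $\eta_0=\sum_{i<j}t^i\bar F_i$. The coefficient of $t^{2j}$ gives $\psi\cdot\bar\psi\in\cK_1+\cK_2$. Choose a $\C(z)$-linear functional $\lambda$ on $\mathcal F$ with $\lambda(1)=0$ and $\lambda(\psi)\ne0$, and extend it $\cK$-linearly to $\cK_1$. Applying $\lambda\otimes\bar\lambda$ gives $|\lambda(\psi)|^2=0$ on $H$, a contradiction.

(ii) Let $\varphi=\sum_{j\ge\kappa}t^jF_j$, where $\kappa\ge1$ and the omitted coefficients are polynomial. Call a rational map $\psi$ \emph{admissible} if there are an integer $K$ and $g\in\C[z,t]$ such that
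$$g\varphi\equiv t^K\psi,\qquad g\varphi^\alpha\equiv0\quad(|\alpha|\ge2)$$
modulo polynomials and terms of order $>K$ in $t$. Admissible maps form a vector space.

Every admissible map is split. Indeed, write $\rho'(F,\bar F)=0$ as $\sum a_{\alpha\beta}\varphi^\alpha\bar\varphi^\beta=0$ with $a_{\alpha\beta}\in\C[z,\chi][[t]]$, and multiply by $g\bar g$. We have $g\varphi^\alpha=p_\alpha+t^K\omega_\alpha$, where $p_\alpha$ is a polynomial and $\omega_\alpha=O(t)$ for $|\alpha|\ne1$. A product containing some $p_\alpha$ or $\bar p_\beta$ has coefficients with denominators in $\zeta$ alone or in $z$ alone. The remaining products add up to $t^{2K}\psi\cdot\bar\psi+O(t^{2K+1})$.

Applying Lemma \ref{degree} to generic linear combinations, we find a common denominator $D$ for all admissible maps, of degree $\le d$ and without zeros in $\Omega$. Suppose that $F_K$ is the first coefficient with a pole along an irreducible hypersurface $E$. Clearing the other denominators produces an admissible map with a pole along $E$. Hence $E\subset\{D=0\}$.

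(iii) We may assume that $D$ is not constant. Let $\mathcal O$ be the ring of rational functions with denominator prime to $D$, and fix a large $K$. In $(\C(z)/\mathcal O)[t]/(t^{K+1})$ let $\mathcal C$ be the $\mathcal O[t]$-submodule generated by the $t\varphi_i$ and the $\varphi^\alpha$, $|\alpha|\ge2$.

We claim that $D\varphi_i\in\mathcal C$. All these elements lie in a submodule isomorphic to $\mathcal O[t]/(D^b,t^{K+1})$, with $b$ large. This ring is Artinian and Gorenstein, so each ideal equals its double annihilator. If the claim failed, some $g\in\mathcal O[t]$ would kill $\mathcal C$ but not $D\varphi_i$. After clearing its denominator, $g$ would define an admissible $\psi$ for which $D\psi$ is not polynomial. This proves the claim.

By Cramer's rule,
$$q\varphi\equiv b_0+\sum_{|\alpha|\ge2}b_\alpha\varphi^\alpha\pmod{t^{K+1}},\qquad q=D^N+O(t),$$
with coefficients in $\mathcal O[t]$. Necessarily $b_0=O(t^\kappa)$. When this equation is solved by iteration, the terms of degree $j$ in $b_0$ have denominator $q^{2j-1}$. So the coefficients of $q^{2j}\varphi$ lie in $\mathcal O$ in all orders below $\min((j+1)\kappa,K+1)$.

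Fix a generic small $u$. Weierstrass preparation at the zeros of $D(u,\cdot)$ gives a monic polynomial $\tilde q(t,w)$ of degree $Nd$ in $w$ such that $\tilde q^{\,2j}\varphi$ has no poles in these orders. Replace the monomials indexing the rows of the Hankel matrix by the polynomials $w^i\tilde q^{\,2j}$, $0\le i<2Nd$. This triangular change is invertible over $\C[t]$. The new $l$th row, $l\ge1$, has order at least $\min(l\kappa/(2Nd),K+1)$. For large $K$ this proves the estimate for generic $u$, and then for $u=0$ by continuity.
\end{proof}

\section{Reflection along Segre chains}

Let $F$ be holomorphic near $b=(u_b,w_b)\in M_{a,r}$ and send $M_{a,r}$ into a small neighborhood of $0$ in $M'$. Consider the row $\lambda=\rho'_y(F(z),\bar F(\zeta))$ on $\cM_{a,r}$. By a \emph{$j$-minor} we mean a $j\times j$ minor of the matrix with rows $X^\alpha\lambda$, $|\alpha|<j$.

Suppose that a $j$-minor $\Delta$, with rows $\alpha_1,\dots,\alpha_j$, is nonzero at $(b,\bar b)$. Let $W(z,\chi)$ be the $N\times(N-j)$ matrix which satisfies $(X^{\alpha_i}\lambda)W=0$ and has the identity in the rows complementary to the columns of $\Delta$. Then
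\begin{equation}\label{minors}
(X^{\alpha_i}\lambda)X_lW=-(X_lX^{\alpha_i}\lambda)W,
\end{equation}
and the entries of $\Delta(X^\alpha\lambda)W$, $|\alpha|\le j$, are zero or $(j+1)$-minors up to sign.

Put $V(z)=W(z,\bar u_b)$, and let $\Phi$ consist of $F$ and the free entries of $V$. If all $(j+1)$-minors vanish identically, then $W=V$ and $\lambda V=0$. (The columns of $V$ are the infinitesimal version of the fibers of the reflected set used in \cite{Fo,PS}.) Hence
\begin{equation}\label{system}
X^{\alpha_i}\rho'(F,\bar F)=0,\qquad \rho'_\eta(F,\bar F)\bar V=0,\qquad (X^{\alpha_i}\lambda)V=0.
\end{equation}

Regard \eqref{system} as a square system for $\Phi(z)$, given $(z,\chi)$ and the jet $j^N\bar\Phi(\zeta)$. Its Jacobian at $(b,\bar b)$ is invertible. Indeed, a variation of $F$ killed by the first group of equations has the form $V\xi$. The second group gives $\xi=0$, because $V^T\rho'_{y\eta}\bar V\ge\frac12I$. The third group then determines the variation of $V$. This argument bounds the inverse by a polynomial of dimensional degree in $|\Delta|^{-1}$ and the size of the jets.

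We iterate along a Segre chain, as in \cite{BER}. For $(s,v)\in\C\times\C^{n-1}$ define $\zeta(s)$ and $z(s,v)$ by
$$\chi=\bar u_b+(s,0,\dots,0),\quad u=u_b+v,\quad (b,\zeta(s)),\ (z(s,v),\zeta(s))\in\cM_{a,r}.$$
For $r=0$ we get $z(s,v)=(u_b+v,\,w_b+2iv\cdot\bar u_b+2isv_1)$, which is biholomorphic off $v_1=0$.

Differentiate the conjugate of \eqref{system} up to $N$ times in $\zeta$ with $u$ fixed, evaluate at $(b,\zeta(s))$, and add \eqref{system} at $(z(s,v),\zeta(s))$. We obtain a square system
\begin{equation}\label{chain}
S(s,v,U;\pi)=0,\qquad U=\big(j^N\bar\Phi(\zeta(s)),\ \Phi(z(s,v))\big),
\end{equation}
with parameter $\pi=(a,r,b,j^{2N}\Phi(b))$. Its Jacobian matrix is block triangular, with determinant $J\ne0$ at $(s,v)=0$. Only finitely many such systems occur. They are analytic in $s,v,a,r,b,F(b)$ and in
$$G=(G_1,G_2)=\big(\bar F(\zeta(s)),\,F(z(s,v))\big),$$
and polynomial in the other variables.

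Take the closure of $\{S=0,\ J\ne0\}$ after compactifying the other components of $U$ projectively, and project it to the $(s,v,G)$-space. By Remmert's theorem the result is an analytic set $A_\pi$ of pure dimension $n$. It contains the graph of $G$, and the sets $A_\pi$ form a definable family.

\begin{lemma}\label{family}
Let $a_\nu\to0$ and $r_\nu\to0+$. Let $F_\nu$ be holomorphic on a fixed ball $B$ centered on $H$, send $M_{a_\nu,r_\nu}$ into $M'$, and tend uniformly to $0$. Let $P$ be a holomorphic germ with $P(0)=0$ and $P_{a_\nu,r_\nu}\not\equiv F_\nu$. Then, along a subsequence and near a fixed point of $B\cap H$,
$$F_\nu=P_{a_\nu,r_\nu}+x_\nu^\beta\,\Psi(x_\nu,\cdot),\qquad x_\nu\in\R_+^l,\quad x_\nu\to0,\quad\beta\ne0.$$
Here $\Psi$ is holomorphic near $\{0\}\times\{D\ne0\}$, the polynomial $D$ has weighted degree $\le d$ and no zeros in $\Omega$, and $\Psi(0,\cdot)$ is a nonzero rational map.

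If $D(0,w)\ne0$ for $|w|=R$, the $m\times m$ Hankel minors of the components of $F_\nu(0,w)$, continued by this formula, are at most $(Cx_\nu^\beta)^{m^2/(4Nd)}$ in modulus. The constant $C$ is independent of $m$ and $\nu$.
\end{lemma}

\begin{proof}
Choose $b_\nu\in M_{a_\nu,r_\nu}$ tending to the center of $B$, such that a minor of the largest possible size is nonzero at $b_\nu$. We may assume that the system \eqref{chain} is the same for all $\nu$.

Let $\Pi$ be the set of triples $(\pi,J,\varepsilon)$, with $r>0$ and $0<\varepsilon<1$, satisfying three conditions:
\begin{itemize}
\item the initial value of $U$ given by $\pi$ solves \eqref{chain} at $(s,v)=0$, with Jacobian $J\ne0$;
\item the resulting germ $G$ extends holomorphically to a fixed small ball, where $|G|\le\varepsilon$;
\item $G_2\in M'$ whenever $z(s,v)\in M_{a,r}$.
\end{itemize}
The analytic variables are kept in small compact neighborhoods. The set $\Pi$ is definable. Indeed, the extension is a continuous section of $A_\pi$, and by cell decomposition such sections are specified by boundedly many choices of branches.

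Apply (C) to the triples given by $F_\nu$, with $\varepsilon_\nu\to0$. The bounded coordinates $a,r,b,F(b),\varepsilon$ become analytic in $x$. For small complex $x$ with $x_1\cdots x_l\ne0$, the implicit function theorem gives a bounded $G$ on a ball of radius $|x_1\cdots x_l|^C$. So the Taylor coefficients of $G$ of order $j$ are $O(|x_1\cdots x_l|^{-Cj})$. They are bounded for $x\in\R^l_+$, hence holomorphic in $x$. By the maximum principle on a torus, $G$ is holomorphic in $(x,s,v)$ near the origin. It vanishes for $x=0$.

Inverting $z(s,v)$ near a small point with $v_1\ne0$ whose limit image $z_0$ lies on $H$, we obtain a holomorphic map $F(x,z)$ near $(0,z_0)$. It satisfies $F(x_\nu,\cdot)=F_\nu$, $F(0,\cdot)=0$, and $\rho'(F,\bar F)=0$ on $\cM_{a(x),r(x)}$. Apply Proposition \ref{formal} on the real lines $x=t\xi$. All Taylor coefficients of $F$ in $x$ are rational. Taking $\xi$ generic shows that their poles lie in one set $\{D=0\}$ of the required kind.

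We now prove convergence off this set. Fix $\xi\in\R_+^l$ and repeat the construction of $A_\pi$ with the additional complex variable $t$. In the normalization of the resulting $(n+1)$-dimensional set, let $Z$ be the component of $\{t=0\}$ through the germ of the graph of $G$. We have $G=0$ on $Z$, so $Z$ is finite over the whole $(s,v)$-space. The projection of the normalization to $(t,s,v)$ is locally biholomorphic at the points of $Z$ outside a proper analytic subset. Hence the series $F(t\xi,z)$ has locally uniformly positive radius of convergence off a closed set of real codimension $2$. The maximum principle on discs extends this to $\{D\ne0\}$. By Baire's theorem, on each compact set the coefficient bounds are uniform for an open set of $\xi$. Thus $F$ is holomorphic near $\{0\}\times\{D\ne0\}$.

The real and imaginary parts of the Taylor coefficients of $F-P_{a(x),r(x)}$ at $z_0$ generate an ideal in $\R\{x\}$. Among finitely many generators choose the largest along a subsequence of $(x_\nu)$. Apply (C) to $x$, this generator, and the quotients of the others by it, on the set where these quotients are bounded by $1$. In the new variables the ideal is generated by a monomial $x^\beta$. This defines $\Psi$.

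An $m\times m$ Hankel minor is holomorphic on a fixed polydisc in $x$ and bounded there by $m!\,C^m$. Apply Proposition \ref{formal}(iii) to all arcs $x_i=\xi_it^{l_i}$, $l_i\ge1$, with $\kappa=\sum\beta_il_i$. Every exponent in the Taylor series of the minor is therefore at least $m^2\beta/(4Nd)$ in each coordinate. The Schwarz lemma gives the estimate.
\end{proof}

We also need an approximate form of the reflection, with degree bounds independent of $M$ and $M'$.

\begin{lemma}\label{few}
There is a dimensional constant $e$ with the following property. Let $L\ge2$, $\varepsilon_\nu\to0$, $a_\nu\in M$ and $|a_\nu|\le\varepsilon_\nu$. Suppose that $f$ extends holomorphically to $|z-a_\nu|<\varepsilon_\nu^3$, with $|f|\le\varepsilon_\nu$. Then, along a subsequence,
$$\partial^\alpha f(a_\nu)=R_\alpha(\xi_\nu)+o(1),\qquad|\alpha|\le L.$$
Here $\xi_\nu\in\C^e$, and the $R_\alpha$ are fixed quotients of polynomials of degree $\le L^e$, with a common denominator nonzero at every $\xi_\nu$.
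\end{lemma}

\begin{proof}
We drop $\nu$. In this proof $c$ and $C$ are dimensional. Put $L_j=(C_0L)^j$, where $C_0$ is a large dimensional constant. Take the largest $j$ such that some $j$-minor has modulus $\ge\varepsilon^{L_j}$ at some $b\in M$ with $|b-a|\le\varepsilon^4$. Then $1\le j\le N$, and we may assume that the minor does not depend on $\nu$.

The $(j+1)$-minors are $O(\varepsilon^{-C})$ on a ball of radius $\varepsilon^3/2$ in the complexification of $M$. They are at most $\varepsilon^{L_{j+1}}$ on the real ball of radius $\varepsilon^4$. By the two constants theorem they are $O(\varepsilon^{cL_{j+1}})$ on the complex ball of radius $3\varepsilon^4$. By \eqref{minors}, the equations \eqref{system} therefore hold up to $O(\varepsilon^{cL_{j+1}-CL_j})$ on a ball of radius $\varepsilon^{CL_j}$ about $(b,\bar b)$. The same is true of \eqref{chain} near $(s,v)=0$. Moreover $U$, $\pi$ and $1/J$ are $O(\varepsilon^{-CL_j})$.

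Implicit differentiation of \eqref{chain} gives the $8L$-jet of $f(z(s,v))$ at $0$ with error $O(\varepsilon^{cL_{j+1}-CLL_j})$, which is $o(1)$ if $C_0$ is large. The formulas are polynomials of degree $\le CL$ in $j^{2N}\Phi(b)$, its conjugate and $1/J$, with coefficients real analytic in $(b,f(b))$.

In the coordinates $v$ and $w'=w-w(z(0,v))$, the map $z(s,v)$ has weighted leading part $(v,s\,l_b(v))$, where $l_b$ is a nonzero linear form. So the $4L$-jet of $f$ at $b$ is a linear function of the jet just found, with coefficients analytic in $b$.

Replace all analytic coefficients, including those of $J$, by their Taylor polynomials of degree $L_{j+1}$ at $0$. Since $b,f(b)=O(\varepsilon)$, the error is still $o(1)$. Finally, the Taylor polynomial of degree $4L$ at $b$ gives the $L$-jet at $a$ up to $O(\varepsilon)$, by Cauchy's estimates. Let $\xi$ consist of $a$, $b$, $j^{2N}\Phi(b)$ and their conjugates.
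\end{proof}

\section{Boundary behaviour of $f$}

From now on $f$ is as in Theorem \ref{point}, and we assume for a contradiction that it does not extend at $0$. For a holomorphic germ $P$ with $P(0)=0$ put
$$\theta_P(r)=\max_{K_0}|(f-P)_r|>0,\qquad K_0=\{|u|^2+|w-2i|^2\le1\}\subset\Omega.$$

By Hurwitz's theorem, the polynomials of norm $1$ and weighted degree $\le d$ without zeros in $\Omega$ form a compact set. None of them vanishes identically on $\{u=0\}$. Hence there is a small dimensional $c>0$ such that each of them has no zeros on
$$W_R=\{|u|\le c,\ \big||w|-R\big|\le c\}$$
for some $R\in[1,2]$. We fix this $c$.

\begin{proposition}\label{scales}
Let $P$ be as above.
\begin{itemize}
\item[(i)] For every small $r$ there is $R\in[1,2]$ such that $f_r$ extends holomorphically to $W_R$. We have $(f-P)_r=O(\theta_P(r))$ on $W_R$ and on each compact subset of $\Omega$. The $m\times m$ Hankel minors of the components of $f_r(0,w)$ on $|w|=R$ are at most $(C\theta_P(r))^{m^2/(4Nd)}$, with $C$ independent of $r$ and $m$.
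\item[(ii)] Every sequence $r\to0$ has a subsequence along which $(f-P)_r/\theta_P(r)$ converges to a nonzero rational map, locally uniformly on $\Omega$ and on a ball centered on $H$.
\end{itemize}
\end{proposition}

\begin{proof}
Call $(a,r)$ \emph{good} if $f_{a,r}$ extends to the interior of some $W_R$, with modulus $\le1$. We claim that, for small $|a|$ and $r$, if $(a,r)$ is good then so is $(a,r')$ for $r\le r'\le2r$.

Otherwise take counterexamples with $a_\nu\to0$ and $r_\nu\to0$. Along a subsequence, the maps $f_{a_\nu,r'_\nu}$ extend boundedly to a fixed ball centered on $H$. They tend to $0$ by the continuity of $f$ and Vitali's theorem. Lemma \ref{family} continues them to every compact subset of $\{D\ne0\}$. Since $D\ne0$ in $\Omega$, the continuation agrees with $f_{a_\nu,r'_\nu}$ on compact subsets of $\Omega$. Choosing $W_R\subset\{D\ne0\}$ gives a contradiction.

If $a\in\Sigma$ is near $0$, then $(a,r)$ is good for all sufficiently small $r$. By the claim it is good for all $r\le r_1$, with $r_1$ independent of $a$. By (A) and Montel's theorem, $(0,r)$ is good for $r\le r_1$.

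Thus Lemma \ref{family} applies to a subsequence of any sequence $f_{r_\nu}$ with $r_\nu\to0$. It gives $\theta_P(r_\nu)\asymp x_\nu^\beta$, and both assertions hold along this subsequence. As the sequence was arbitrary, the constants in (i) are uniform.
\end{proof}

Part (b) of the next lemma is in the spirit of the theorem of Cima and Suffridge \cite{CS}.

\begin{lemma}\label{limit}
Let $s\ge1$ be an integer.
\begin{itemize}
\item[(a)] For small $r$,
$$\theta_P(r)\le C\Big(r^s+\max_{|\alpha|<3s}\ \max_{3/2\le t\le2}|\partial_u^\alpha(f-P)_r(0,it)|\Big).$$
\item[(b)] Let $\varphi$ be a limit as in Proposition \ref{scales}(ii), along a sequence with $r^s=o(\theta_P(r))$. If $\varphi$ is homogeneous of weight $s-1$, then it is a polynomial map.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\theta=\theta_P(r)$, and let $\varphi$ be any limit with $r^s=o(\theta)$. Near a real point of $\cM_{0,r}$, \eqref{taylor} gives
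$$0=\rho'(f_r,\bar P_r)+\big[\rho'(P_r,\bar f_r)-\rho'(P_r,\bar P_r)\big]+\theta^2(\varphi\cdot\bar\varphi+o(1)).$$
Let $|\gamma|=s$ and $|\gamma'|=3s$. For fixed $\zeta$ the bracket is holomorphic and $O(\theta)$ for $|u|<\varepsilon/r$. So $Y^\gamma$ makes it $O(\theta r^s)$ near our point. The first term is holomorphic and bounded for $z$ in a fixed ball and $|\chi|<\varepsilon/r$, where the coefficients of $Y_j$ are $O(1/r)$. So $X^{\gamma'}Y^\gamma$ makes it $O(r^{2s})$ near our point. Dividing by $\theta^2$, we obtain
\begin{equation}\label{XY}
X^{\gamma'}Y^\gamma(\varphi\cdot\bar\varphi)=0\quad\text{on }\cH.
\end{equation}

If (a) fails, some such $\varphi$ vanishes to an order $j\ge3s$ along $\{u=0\}$. Let $\varphi_j$ be its part of degree $j$ in $u$. In the coordinates $(u,\chi,w)$ we have $Y_l=\partial_{u_l}+2i\chi_l\partial_w$. The terms of lowest degree in $(u,\chi)$ in \eqref{XY} give
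$$\partial_\chi^{\gamma'}\partial_u^\gamma\big(\varphi_j(u,w)\cdot\bar\varphi_j(\chi,w)\big)=0$$
for all $\gamma,\gamma'$ as above. This is impossible for a nonzero form of bidegree $(j,j)$.

For (b), write $\varphi=g/D$ in lowest terms, and let $e$ be an irreducible factor of $D$. By \eqref{XY}, $(Y^\gamma\varphi)\cdot\bar\varphi$ lies in $\C(z)[\chi]$, so it has no pole along $\{\bar e=0\}$. Hence, for a generic zero $\zeta$ of $\bar e$, the function $\varphi(z)\cdot\bar g(\zeta)$ on $\cH$ is a polynomial in $u$ of degree $<s$. By Lemma \ref{cone} this forces $D=w^\mu$.

Suppose that $\mu\ge1$, and write $g=\sum g_j(u)w^j$. For $\tau=0$ the function above equals
$$\sum_jg_j(u)\cdot\bar g_0(\chi)(2iu\cdot\chi)^{j-\mu}.$$
Its $j$th term has degree $s-1+\mu-j$ in $u$. The term with $j=0$ is nonzero and has degree $\ge s$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{point}}

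Let $\ell$ be the supremum of the numbers $s$ such that $\theta_P(r)=O(r^s)$ for some polynomial map $P$. The maximum principle on the slices $\{w=\mathrm{const}\}$ gives $\ell\ge k$. The terms of $P$ of weight $<s$ are uniquely determined. We distinguish two cases:
\begin{itemize}
\item[(1)] $\ell=\infty$;
\item[(2)] $\ell<\infty$.
\end{itemize}

\subsection{The case (1)}
The polynomials define a formal map. If $\theta_P(r)=O(r^s)$, then $\rho'(P_r,\bar P_r)=O(r^s)$ on $M_{0,r}\cap W_R$ by Proposition \ref{scales}(i). So $\rho'(P,\bar P)|_M$ has no terms of weight $<s$. The formal map therefore sends $M$ into $M'$, and by (B) it converges to a germ $P$.

Now $\theta_P(r)=O(r^s)$ for every $s$. But Proposition \ref{scales}(i), applied to $\delta_2K_0$, gives $\theta_P(2r)\le C\theta_P(r)$. Since $\theta_P>0$, this is a contradiction.

\subsection{The case (2)}
Fix a polynomial map $P$ with $\theta_P(r)=O(r^{\ell-\varepsilon})$ for all $\varepsilon>0$, and put $L=\lceil40\ell\rceil$. We shall require finitely many times that $\ell$ exceed a dimensional constant. These requirements define $k(n,N)$. Constants implicit in $O(\cdot)$ may depend on $f$ and $L$.

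Let $h(w)$ be a component of $f(0,w)$. For small $\rho$ let $R_\rho$ be the radius given by Proposition \ref{scales}(i) for $r=\sqrt\rho$. Put
$$A(\rho)=\{\big||w|-R_\rho\rho\big|\le c\rho/4\},\qquad \Gamma=\{|\arg w-\pi/2|\le\pi/4\}.$$
The next proof adapts Gonchar's method of continuation by fast rational approximation \cite{Go}.

\begin{lemma}\label{pade}
There is a dimensional integer $d_1$ with the following property. For small $\rho$ there are a polynomial $q$ of degree $\le d_1$ with $\max_{|w|\le\rho}|q|=1$, and a holomorphic function $g=O(1)$ on $|w|\le(R_\rho+c/4)\rho$, such that
$$|qh-g|\le\rho^{10L}$$
on $A(\rho)$, on $\Gamma\cap\{\rho^5\le|w|\le\rho/2\}$, and on $A(\sigma)$ for $\rho^2\le\sigma\le\rho/10$.
\end{lemma}

\begin{proof}
Replace $w$ by $\rho w$, and put $R=R_\rho$ and $\theta=\rho^{\ell/3}$. The $m\times m$ Hankel minors are at most $\theta^{c_1m^2}$, where $c_1=1/(4Nd)$.

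Fix $j\ge1$. Let $\Delta_m$ be the largest modulus of an $m\times m$ minor in the first $j+1$ rows, with $\Delta_0=1$. For some $m\le j$ we have $\Delta_m\ne0$ and $\Delta_{m+1}\le\theta^{c_1j}\Delta_m$. Cramer's rule gives a polynomial $q_j$ of degree $\le j$, with $\max_{|w|\le1}|q_j|=1$, such that the Fourier coefficients of negative index of $q_jh$ on $|w|=R$ are at most $C^j\theta^{c_1j}$.

Let $g_j$ be the regular part of the Laurent series of $q_jh$, and put $E_j=q_jh-g_j$. Then $|q_j|,|g_j|\le C^j$ for $|w|\le R+c/2$, and $|E_j|\le C^j\theta^{c_1j}$ for $|w|=R+c/4$. By the maximum principle, inside this circle
\begin{equation}\label{cross}
|q_{j'}E_j-q_jE_{j'}|=|q_jg_{j'}-q_{j'}g_j|\le C^{j'}\theta^{c_1j},\qquad j'\ge j.
\end{equation}
The sub-mean inequality for $\log|E|$ shows that every holomorphic $E$ satisfies
\begin{equation}\label{divide}
|E(w_0)|\le(C/t)^j\max_{|w-w_0|=t}|q_jE|,\qquad |w_0|,t\le1.
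\end{equation}

We claim that $|E_j|\le\theta^{c_2j}$ on the segment $[it/2,it]$, for all $j$ and all dyadic $t\in[\rho^5,1/2]$. For $t=1/2$ this follows from the two constants theorem, with a dimensional $c_2\le c_1/2$.

Assume the claim for $t$. The two constants theorem gives $|E_{bj}|\le\theta^{2c_2j}$ on $\Gamma\cap\{t/8\le|w|\le t\}$, where $b$ is an absolute integer. Apply \eqref{cross} with $j'=bj$, and then \eqref{divide}. On $[it/4,it/2]$ we get
$$|E_j|\le(C/t)^{bj}\theta^{2c_2j}\le\theta^{c_2j},$$
provided $c_2\ell>18b$. This proves the claim.

One more use of the two constants theorem gives $|E_j|\le\theta^{c_3j}$ on the sets in the statement, with $c_3$ dimensional. Since $L\le41\ell$, a dimensional $j=d_1$ suffices.
\end{proof}

The count in the next proof is a quantitative form of the principle behind Abhyankar's inequality: algebraic functions of few parameters have few orders of magnitude.

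\begin{proposition}\label{line}
There is a polynomial $T$ with $h(it)=T(it)+O(t^{4\ell})$ as $t\to0+$.
\end{proposition}

\begin{proof}
\emph{Step 1: residues.} Put $\rho_\nu=2^{-2^\nu}$, and let $q_\nu,g_\nu$ be given by Lemma \ref{pade}. Choose a circle $\gamma_\nu\subset A(\rho_\nu)$ centered at $0$, at distance at least $\mathrm{const}\cdot\rho_\nu$ from the zeros of $q_{\nu-1}q_\nu$. Let $c^\nu_j$ be the Laurent coefficients of $h$ on $\gamma_\nu$. Then
\begin{equation}\label{jump}
c^{\nu+1}_j=c^\nu_j+e^\nu_j+O(\rho_\nu^{7L}),\qquad|j|\le L,
\end{equation}
where $-e^\nu_j$ is the sum of the residues of $w^{-j-1}g_\nu/q_\nu$ between $\gamma_{\nu+1}$ and $\gamma_\nu$.

Let polynomials act on sequences by $(we)_j=e_{j-1}$. The sequence $e^\nu$ is killed by the monic factor $p_\nu$ of $q_\nu$ whose zeros lie between the two circles. These zeros are $O(\rho_\nu)$, so for fixed $j\le j'$
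\begin{equation}\label{decay}
e^\nu_j=O\Big(\rho_\nu^{j'-j}\max_{j'\le j''<j'+d_1}|e^\nu_{j''}|\Big).
\end{equation}
Let $s_\nu$ be the least $j\ge0$ with $|e^\nu_j|\ge\rho_\nu$, or $\infty$ if there is none. In Steps 2--4 we show that $s_\nu>L/2$ for all large $\nu$.

\emph{Step 2: a block of scales.} Suppose not. Put
$$m=\lceil(\log L)^2\rceil,\qquad B=\lceil\log_2L\rceil,\qquad K=d_1(m+1)B+d_1,$$
$$t_a=\lfloor L/2\rfloor+a\lfloor L/(4m)\rfloor\qquad(0\le a\le m).$$
Take $\nu_1$ arbitrarily large with $s_{\nu_1}\le t_0$. For $1\le a<m$ let $\nu_{a+1}$ be the least $\nu\ge\nu_a+B$ with $s_\nu\le t_a$. Put $J=\nu_m+1$. Estimates below refer to $\nu_1\to\infty$, and we pass to subsequences freely.

Between $\gamma_{J+1}$ and $\gamma_J$ there is an annulus $\sigma\rho_J^b\le|w|\le\sigma\rho_J^{-b}$ free of zeros of $q_J$, with $b>0$ dimensional. Let $c_j$ be the Laurent coefficients of $g_J/q_J$ there. Up to $O(1)$, they are obtained from $c^J_j$, $|j|\le L$, by adding a sequence killed by $p_J$.

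For a suitable dimensional multiple $L'$ of $L$ we have
$$h=\sum_{|j|\le L'}c_jw^j+O(\rho_J^{9L})\quad\text{on }A(\sigma).$$
Choose $w_0$ on the middle circle of $A(\sigma)$ with $(0,w_0)\in M$. By Cauchy's estimates, the Taylor polynomial of $w^{L'}h$ of degree $2L'$ at $w_0$ gives $c_0,\dots,c_L$ up to $O(1)$.

By Proposition \ref{scales}(i), Lemma \ref{few} applies at $(0,w_0)$ with $\varepsilon=\sigma^{2/5}$ and with $2L'$ in place of $L$. Hence $c_j=\tilde c_j+O(1)$ for $0\le j\le L$. Here the $\tilde c_j$ are the values, at a point $\xi\in\C^{e'}$, of fixed rational functions with a common denominator and degree $\le L^{e'}$. The constant $e'$ is dimensional.

\emph{Step 3: recovering the scales.} Fix $1\le a\le m$ and put $\nu=\nu_a$. Call $\mu\le J$ \emph{relevant} if it lies in $[\nu-B,\nu)$ or in $[\nu_{a'},\nu_{a'}+B)$ for some $a'\ge a$. There are at most $(m+1)B$ relevant indices, and $J$ is one of them. Every other $\mu\in[\nu-B,J]$ has $s_\mu>t_a$. Also $c_j^{\nu-B}=O(\rho_{\nu-B}^{-L})=O(\rho_\nu^{-1})$.

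Summing \eqref{jump}, we find
$$\tilde c_j=e^\nu_j+e^*_j+O(\rho_\nu^{-1}),\qquad0\le j\le t_a.$$
The sequence $e^*$ is killed by the product $p^*$ of the $p_\mu$ over the relevant $\mu\ne\nu$. Its degree is at most $K-d_1$.

Choose a nonzero polynomial $Q$ of degree $\le K$ such that $(Q\tilde c)_j=0$ for $t_a-K<j\le t_a$. By Cramer's rule its nonzero coefficients can be taken to be, up to sign, minors of size $\le K$ in the $\tilde c_j$. Normalize $Q$ so that its largest coefficient has modulus $1$. Then
\begin{equation}\label{small}
(p^*Qe^\nu)_j=O(\rho_\nu^{-1}),\qquad t_a-d_1<j\le t_a.
\end{equation}

We claim that $Q$ has a zero with $\rho_\nu^2/2\le|w|\le4\rho_\nu$. Otherwise $|p^*Q|\ge\mathrm{const}\cdot\rho_\nu^{4K}$ at the zeros of $p_\nu$, by the choice of the circles. Consider the space of sequences killed by $p_\nu$, normed by the entries with $t_a-d_1<j\le t_a$. On it the operator $p^*Q$ has norm $O(1)$ and determinant of modulus at least $\mathrm{const}\cdot\rho_\nu^{4Kd_1}$. Since $s_\nu\le t_{a-1}$, \eqref{small} and \eqref{decay} give
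$$e^\nu_{s_\nu}=O\big(\rho_\nu^{\lfloor L/(4m)\rfloor-d_1-4Kd_1-1}\big).$$
As $K$ is at most a dimensional multiple of $(\log L)^3$, this is $o(\rho_\nu)$ for large $L$. That contradicts the definition of $s_\nu$ and proves the claim.

At this zero the two largest terms of $Q$ are comparable. So there is a quotient $Z_a$ of two nonzero minors with
$$C^{-1}\rho_{\nu_a}^{2K}\le|Z_a|\le C\rho_{\nu_a}.$$

\emph{Step 4: counting.} Since $2^B\ge L>4K$, we have $Z_1\to0$ and $Z_{a+1}=o(Z_1\cdots Z_a)$. Write $Z_a=U_a(\xi)/V_a(\xi)$, where $U_a,V_a$ are fixed polynomials of degree $\le KL^{e'}$, nonzero at $\xi$. Consider the $2^m$ polynomials
$$\prod_{a\in I}U_a\prod_{a\notin I}V_a,\qquad I\subset\{1,\dots,m\}.$$
The quotient of the values at $\xi$ of any two of them tends to $0$ or to $\infty$. Hence they are linearly independent, and
$$2^m\le(mKL^{e'}+1)^{e'}.$$
Since $m\ge(\log L)^2$, this fails once $L$ exceeds a dimensional constant.

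\emph{Step 5: the expansion.} We now know that $s_\nu>L/2$ for large $\nu$. Put $L_1=\lfloor L/2\rfloor-d_1$. By \eqref{jump} and \eqref{decay},
$$c_j^\nu=c^\infty_j+O(\rho_\nu^{L_1+1-j}),\qquad-d_1\le j\le L_1.$$
Here $c_j^\infty=0$ for $j<0$, because $h$ is bounded on the circles. Let $T=\sum_{j=0}^{L_1}c_j^\infty w^j$.

In the variable $w/\rho_\nu$, the bounded holomorphic function $g_\nu-q_\nu T$ has Taylor coefficients $O(\rho_\nu^{L_1})$ up to order $L_1$, as one sees by integrating over $\gamma_\nu$. So it is $O(\rho_\nu^{L_1})$ for $|w|\le2\rho_\nu^2$. Lemma \ref{pade} and \eqref{divide} give
$$(h-T)(it)=O(\rho_\nu^{L_1-3d_1}),\qquad\rho_\nu^4\le t\le\rho_\nu^2.$$
These intervals cover all small $t$, and $L_1-3d_1\ge16\ell$ for large $\ell$.
\end{proof}

We can now finish the proof. The linear change $u\mapsto u+vw$ preserves the form of the equation of $M$. By Proposition \ref{scales}(i) it preserves $\theta_P$ up to a bounded factor. So Proposition \ref{line} holds for $f(vw,w)$, for every $v\in\C^{n-1}$.

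Write $f-P=\sum h_\alpha(w)u^\alpha$. For $w=it$, Cauchy's estimates give
$$(f-P)(vw,w)=\sum_{|\alpha|<6\ell}v^\alpha w^{|\alpha|}h_\alpha(w)+O(t^{3\ell}).$$
Using finitely many $v$, we see that $w^{|\alpha|}h_\alpha(w)$ is a polynomial up to $O(t^{3\ell})$ for each $|\alpha|<6\ell$.

Take $s=\lfloor\ell\rfloor+2$, $|\alpha|<3s$ and $3/2\le t\le2$. Then $\partial_u^\alpha(f-P)_r(0,it)$ has an expansion in integer powers of $r$, with remainder $O(r^{\ell+1})$. It is also $O(r^{\ell-\varepsilon})$ for every $\varepsilon>0$. Hence, for some $\ell'\in(\ell,s)$,
\begin{equation}\label{jets}
\partial_u^\alpha(f-P)_r(0,it)=r^\ell b_\alpha(t)+O(r^{\ell'}),
\end{equation}
and all $b_\alpha$ vanish unless $\ell$ is an integer. If they all vanish, Lemma \ref{limit}(a) gives $\theta_P(r)=O(r^{\ell'})$, contrary to the definition of $\ell$.

Otherwise $\ell$ is an integer, and $\theta_P(r)\asymp r^\ell$ by the same lemma. Let $\varphi$ be a limit of $r^{-\ell}(f-P)_r$ along a sequence $r\to0$. It is rational by Proposition \ref{scales}(ii). The maps $\lambda^{-\ell}\varphi\circ\delta_\lambda$, $\lambda>0$, are also such limits. They are locally uniformly bounded in $\Omega$, and all have the derivatives $b_\alpha$ along the axis.

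Letting $\lambda\to\infty$, we obtain a limit $\varphi_0$ with the same derivatives which is homogeneous of weight $\ell$. By Lemma \ref{limit}(b), applied with the integer $\ell+1$, it is a polynomial map. For $P+\varphi_0$ in place of $P$, formula \eqref{jets} holds with all $b_\alpha=0$. Lemma \ref{limit}(a) now gives $\theta_{P+\varphi_0}(r)=O(r^{\ell'})$, again contrary to the definition of $\ell$.

Both cases are impossible, so $f$ extends holomorphically at $0$. This proves Theorems \ref{point} and \ref{main}. \qed

\end{document}
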